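# Big Bang Genealogies in the Biased Voter Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ancestry of cells in the biased voter (Williams–Bjerknes) model of a growing tumor in dimensions $d\ge2$, the case left open by Durrett and Fan. No scaling limit is taken and nothing is assumed about the limit shape. Our first result is that in the plane the limit shape has no corners. Our main result is that the normal to the shape is almost conserved along ancestral lineages, all the way back to a time of order one. Hence cells in directions with different normals have no common ancestor after a bounded time from initiation, however old the tumor is, and uncountably many lines of descent survive forever. A late mutation can never occupy appreciably more of the tumor than the fraction lying under one flat edge of the shape. We do not exclude flat edges, but this fraction is at most $1/4$ and tends to 0 as the deme size grows. In every dimension we show that, for large demes, mutations that are common at time $t$ arose before time $t^\epsilon$.

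*MSC:* 60K35, 92D25. *Keywords:* biased voter model, genealogies, limit shape, tumor heterogeneity.

## 1. Introduction

Sequencing of colon tumors led Sottoriva et al. [18] to a "Big Bang" picture of cancer. Mutations shared by many cells date from the very beginning, and later ones stay confined to small parts of the tumor. Microbial colonies behave similarly: a few founders each acquire a sector of the colony and keep it [10]. Durrett and Fan [6] set the goal of deriving such patterns from a spatial particle system. They analyzed a one-dimensional biased voter model through a scaling limit and left $d\ge2$ open. There the predictions for tumors come from heuristics [5, 7] or from exactly solvable substitutes for the model [8].

Here we study their particle system in $d\ge2$ with its parameters held fixed. There is one cell, tumor or normal, at each site of
$$\mathbb Z^d\times\{1,\dots,M\}.$$
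The first coordinate of a site is its *deme*, and sites are neighbors if their demes are adjacent. The parameters are $r\ge0$ and $\theta>0$. The case $M=1$ is the model of Williams and Bjerknes [20].

In geometric statements we identify a site with its deme, and a subset of $\mathbb R^d$ with the sites whose demes it contains. Constants $c,C>0$ may depend on $d,M,r,\theta$ and may change from line to line.

### 1.1. Open paths and lineages

For each ordered pair of neighbors $(y,x)$, draw *voter arrows* from $y$ to $x$ at rate $r/M$ and *selective arrows* at rate $\theta/M$, using independent Poisson processes on $\mathbb R$. At a voter arrow, the cell at $x$ is replaced by a daughter of the cell at $y$. At a selective arrow this happens only if the cell at $y$ is a tumor cell. These are the tracer dynamics of [6].

An *open path* is a right-continuous path that jumps only along arrows and never sits at a site when a voter arrow arrives there. We write $(x,s)\to(y,t)$ if an open path joins these points. The tumor at time $t$ is
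$$\xi_t=\{y:(x,0)\to(y,t)\text{ for some }x\in\xi_0\}.$$
We take $\xi_0$ finite and nonempty. The tumor *survives* if $\xi_t\ne\emptyset$ for all $t$, which has positive probability.

For $x\in\xi_t$ and $s\le t$, let $X^{x,t}_s$ be the location at time $s$ of the ancestor of the cell at $(x,t)$. We use two properties of this lineage.

- It is an open path.
- Traced backward, it follows every arrow it meets as long as all of its neighbors are tumor cells. The backward path that always follows every arrow is a simple random walk, which we call the *neutral walk*.

### 1.2. The limit shape

Bramson and Griffeath [4] proved a shape theorem for $M=1$. We need a quantitative version. Say that a sequence of events indexed by $n$ holds *with overwhelming probability* (w.o.p.) if the probabilities of the complements decay faster than every power of $n$. Throughout, $a=4/5$.

**Lemma 1.** *There is a norm $\|\cdot\|$ on $\mathbb R^d$, with unit ball $B$ invariant under the lattice symmetries, such that the following event $G_n$ holds w.o.p. For all sites $x$ and real times $s$ with $|x|,|s|\le n^{10^4}$, and all $t\in[0,n]$:*

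*(G1) Every open path of duration $t$ from $(x,s)$ has displacement of norm at most $t+n^a$.*

*(G2) For each $v\in B$ there is an open path $\gamma$ on $[s-n,s]$ ending at $x$ with $\|\gamma(s-u)-x+uv\|\le n^a$ for all $u\le n$.*

*(G3) If an open path of duration $\sqrt n$ starts at $(x,s)$, then $(x,s)\to(y,s+t)$ whenever $\|y-x\|\le t-n^a$.*

*(G4) The neutral walk from $(x,s)$ stays within norm distance $n^a$ of $x$ for time $n$.*

By the Borel–Cantelli lemma, (G1) and (G3), almost surely on survival
$$(t-2t^a)B\subset\xi_t\subset(t+2t^a)B\quad\text{for all large }t.\tag{1}$$

Call a linear functional $\phi$ *admissible* if $\phi\le\|\cdot\|$. It *supports $B$ at $x$* if also $\phi(x)=\|x\|$.

**Theorem 1.** *Let $d=2$. If $\|v\|=1$, $0<\delta\le1/2$, and $\phi,\phi'$ are admissible with $\phi(v),\phi'(v)\ge1-\delta$, then*
$$|\phi-\phi'|\le C(\log 1/\delta)^{-c}.$$
*In particular, $\partial B$ is a $C^1$ curve.*

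*Why is Theorem 1 true?* At a corner there are two supporting lines, and a path has a lag behind each. A path confined to a narrow window cannot reduce either lag by much. If it could, we would travel along a side of the corner at almost no cost, try one window after another, and beat (G1). So both lags are nearly increasing. A path in a wide window must then spend most of its time in narrow ones, and the lifetime of a window grows about linearly with its width. But (G2) makes it grow faster.

When $r=0$ and $M=1$, $\xi_t$ is first-passage percolation with exponential weights. A recent OpenAI preprint [17] asserts that its shape is $C^1$ and strictly convex. Janjigian, Rassoul-Agha and Seppäläinen [12] adapt the differentiability argument to last-passage percolation. For $r>0$, tumor cells are lost and there is no such description by passage times. We also need the modulus of continuity. Our proof does not use [12, 17]. We have not compared it with theirs, and they may share ideas.

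### 1.3. Genealogies in the plane

For $x\neq0$, let $\nu(x)$ be the outward unit normal to $B$ at $x/\|x\|$. Our main result is the following.

**Theorem 2.** *Let $d=2$. Almost surely on survival there is an $S<\infty$ such that for all $t\ge s\ge S$ and all $x\in\xi_t$ with $\|x\|\ge t^{9/10}$,*
$$|\nu(X^{x,t}_s)-\nu(x)|\le\omega(s):=C(\log s)^{-c}.$$

The excluded cells are a vanishing fraction of the tumor. The bound does not depend on $t$. Thus two cells whose normals differ by more than $2\omega(s)$ have distinct ancestors at time $s$, no matter when they are sampled.

*Why is Theorem 2 true?* Inside the tumor a lineage is a random walk and hardly moves, so it meets the front at about time $\|x\|$. Before then it must have kept pace with the front. It was therefore never more than $Ct^{4/5}$ behind the moving line with normal $\nu(x)$. By Theorem 1 this nearly determines its normal at time $t^{9/10}$. We repeat the argument from there, and the errors are summable.

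Let $p$ be the largest fraction of the area of $B$ covered by a triangle with one vertex at 0 and the opposite side in $\partial B$. Symmetry gives $p\le1/4$, and $p=0$ if $B$ is strictly convex. Let $F(s,t)$ be the largest fraction of $\xi_t$ descended from one cell alive at time $s$. It bounds the frequency at time $t$ of any neutral mutation that arose between times $s$ and $t$.

**Theorem 3.** *Let $d=2$ and condition on survival.*

*(i) Almost surely, $\limsup_{s\to\infty}\sup_{t\ge s}F(s,t)\le p$.*

*(ii) Sample two cells independently and uniformly from $\xi_t$. Let $\tau_t$ be the last time their lineages coincide, or 0 if they never do. Then*
$$\lim_{s\to\infty}\limsup_{t\to\infty}P(\tau_t>s)\le p.$$

*(iii) Almost surely, for every unit vector $\nu_0$ there is an infinite line of descent $(X_s)$ with $\nu(X_s)\to\nu_0$. For all large $s$, at least $c(\log s)^c$ of the cells alive at time $s$ have descendants at all later times.*

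The closest earlier result is due to Kordzakhia and Lalley [14]. For $r=0$ and $M=1$ they showed that two labels can coexist, assuming that $B$ is uniformly curved. De Lima [15] treats their model on random geometric graphs, where the shape is a ball. The multiscale argument that turns geometry of the shape into straightness of paths goes back to Newman [16].

For geodesics in first-passage percolation, coexistence is known without assumptions on the shape [9, 11]. Lineages here are not geodesics, so those results do not apply.

### 1.4. Large demes and higher dimensions

Durrett and Fan were concerned with large demes. In that regime flat pieces of $\partial B$ are small in every dimension.

**Theorem 4.** *Fix $d\ge2$, $r$, $\theta$ and $\epsilon\in(0,1)$. If $M$ is large enough, then almost surely on survival $F(t^\epsilon,t)\le\epsilon$ for all large $t$. When $d=2$, also $p\to0$ as $M\to\infty$.*

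### 1.5. Concluding remarks

We have not proved that $p=0$. For $r=0$ and $M=1$ this is asserted in [17], and it then turns Theorem 3(ii) into tightness of $\tau_t$. In $d\ge3$ we do not know the analogue of Theorem 1, which is the only missing ingredient for Theorem 2. The logarithmic rates are presumably far from sharp.

Section 2 deduces Theorems 2 and 3 from Lemma 1 and Theorem 1. Sections 3 and 4 prove Theorem 1. The proof of Lemma 1 is postponed to Section 5, and that of Theorem 4 to Section 6.

## 2. Proofs of Theorems 2 and 3

Work on the event of survival. Choose $S$, larger than a suitable constant, so that $G_n$ holds for $n\ge S$ and (1) holds for $t\ge S$. The next lemma is valid in every dimension.

**Lemma 2.** *Let $u\ge s\ge\max(S,u^{9/10})$, and let $x\in\xi_u$ have $\|x\|\ge u^{9/10}$. Write $X=X^{x,u}$, and let $\phi$ support $B$ at $x$. Then*
$$\|X_s\|\ge\tfrac12u^{9/10},\qquad\phi(X_s)\ge(1-22u^{-1/10})\|X_s\|.$$

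*Proof.* We use $G_n$ with $n=\lceil u\rceil$, so that $n^a\le2u^a$. Put $u'=\min(u,\|x\|+5u^a)$.

By (G4), the neutral walk from $(x,u)$ stays in $(\|x\|+2u^a)B$. If $u'<u$, then by (1) the tumor contains $(\|x\|+3u^a)B$ throughout $[\max(u',s),u]$. The lineage therefore equals the neutral walk on that interval. In either case it stays within $2u^a$ of $x$ there.

If $s\ge u'$, this gives $\|X_s\|\ge\|x\|-2u^a$ and $\|X_s\|-\phi(X_s)\le4u^a$.

If $s<u'$, then (G1) gives
$$\phi(X_s)\ge\phi(X_{u'})-(u'-s)-2u^a\ge\|x\|-u'+s-4u^a\ge s-9u^a,$$
while $\|X_s\|\le s+2u^a$ by (1).

In both cases $\|X_s\|\ge\frac12u^{9/10}$ and $\|X_s\|-\phi(X_s)\le11u^a$. ∎

*Proof of Theorem 2.* Let $u_0=t$ and $u_{k+1}=\max(s,u_k^{9/10})$, and stop at the first $K$ with $u_K=s$. If $k+1<K$, Lemma 2 gives $\|X_{u_{k+1}}\|\ge u_{k+1}/2\ge u_{k+1}^{9/10}$, so the lemma can be applied again.

By Lemma 2 and Theorem 1,
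$$|\nu(X_{u_{k+1}})-\nu(X_{u_k})|\le C(\log u_k)^{-c}.$$
Since $\log u_k\ge(10/9)^{K-1-k}\log s$, the sum over $k<K$ is at most $C(\log s)^{-c}$. ∎

*Proof of Theorem 3.* (i) By Theorem 2, the descendants at time $t$ of a cell alive at time $s\ge S$ lie in the union of $t^{9/10}B$ and a sector $\{x:|\nu(x)-\nu_0|\le\omega(s)\}$. By (1), the fraction of $\xi_t$ in a sector converges to the corresponding fraction of the area of $B$, uniformly over sectors.

As $\omega(s)\to0$, the largest such fraction decreases to the largest atom of the law of $\nu(U)$, where $U$ is uniform on $B$. This atom has mass $p$.

(ii) Given the process, the probability that the two cells have the same ancestor at time $s$ is at most $F(s,t)$. Apply (i) and bounded convergence.

(iii) Choose $v\in\partial B$ with $\nu(v)=\nu_0$, and let $x_t$ be a site nearest to $tv/2$. Then $x_t\in\xi_t$ for large $t$, and $\nu(x_t)\to\nu_0$. There are finitely many tumor cells at each time. So along a subsequence,  the ancestor of $(x_t,t)$ at each integer time is eventually constant.

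These ancestors form an infinite line of descent with $|\nu(X_s)-\nu_0|\le\omega(s)$ for $s\ge S$. Values of $\nu_0$ more than $2\omega(s)$ apart give different cells at time $s$. ∎

## 3. Paths at a corner

In this section and the next, $d=2$. For $0<\eta\le1/2$ let
$$\mathcal C_\eta=\{\lambda\in\mathbb R^2:\lambda_1\ge\eta\lambda_2,\ \lambda_2\ge\eta\lambda_1\}.$$
An *$(\eta,\epsilon)$-corner* consists of a point $v\in\partial B$ and admissible functionals $\phi_1,\phi_2$ such that, with $\Phi=(\phi_1,\phi_2)$,
$$\phi_i(v)\ge1-\epsilon^{1000}\quad(i=1,2),\tag{2}$$
$$\Phi(v-B)\supset\{\lambda\in\mathcal C_\eta:\lambda_1+\lambda_2\le\epsilon\}.\tag{3}$$
The map $\Phi$ is bounded, and by (3) the set $\Phi(B)$ has area at least $c\epsilon^2$. So $\Phi$ is invertible and $|\Phi^{-1}|\le C\epsilon^{-2}$.

**Lemma 3.** *There are $\eta,\epsilon_0>0$ such that $B$ has no $(\eta,\epsilon)$-corner with $\epsilon<\epsilon_0$.*

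To prove this, suppose we have such a corner. Define the *lag* of a space-time point, and the *window* with center $z\in\mathbb R^2$ and radius $w$, by
$$L(x,s)=\Phi(sv-x),\qquad\mathcal W(z,w)=\{(x,s):|L(x,s)-z|_\infty\le w\}.$$
The open paths lying in a window are determined by the arrows whose heads are in that window. A space-time translate of a window is a window of the same radius.

We record two consequences of $G_n$, valid in the region it covers. First, by (G1) and (2), along an open path of duration $t\le n$,
$$L_i\text{ decreases by at most }n^a+t\epsilon^{1000}.\tag{4}$$
Second, suppose an open path of duration at least $\sqrt n$ ends at $(y,s)$. Then
$$\text{its starting point is joined to }(y',s+U)\text{ whenever }\|y'-y\|\le U-2n^a\text{ and }U\le n/2.\tag{5}$$
To see this, apply (G1) and (G3) at the point of the path at time $s-\sqrt n$.

### 3.1. Lag cannot be made up

**Lemma 4.** *Given an integer $m\ge1$ and $\beta\in(0,1)$, there are $\eta,\epsilon_0>0$ such that the following holds at every $(\eta,\epsilon)$-corner with $\epsilon<\epsilon_0$. Let $\epsilon^{-10}\le w\le\epsilon^{-600}$ and $z\in\mathbb R^2$. With probability at least $1-\beta$, there is no open path in $\mathcal W(z,mw)$ that*

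- *has duration at most $\epsilon^{-1000}$,*
- *starts or ends at time 0, and*
- *has $L_1$ or $L_2$ smaller by at least $w$ at its end than at its start.*

*Proof.* Put
$$\beta'=\beta/(32m)^2,\qquad\alpha=\beta'/4,\qquad\eta=\alpha/(15m).$$
Suppose such a path exists with probability greater than $\beta$. Cover $z+[-mw,mw]^2$ by $(16m)^2$ squares of side $w/8$. We may specify whether the path starts or ends at time 0, which coordinate decreases, and which square contains its lag at time 0, and still have an event $E$ of probability at least $\beta'$. By symmetry, assume that $L_1$ decreases. We first treat paths that start at time 0.

The set $\Phi(\mathbb Z^2)$ comes within distance $C$ of every point of $\mathbb R^2$. So for any $z'\in\mathbb R^2$ and $s\in\mathbb R$ we can translate $E$ to an event $E(z',s)$ of the same probability, whose paths start at time $s$ with $|L-z'|_\infty\le w/8$ and stay in $\mathcal W(z',3mw)$.

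**Trials.** Let $u=50mw/\epsilon$, $N=\lceil\epsilon^{-5000}\rceil$ and $(z_1,s_1)=(0,0)$. For $j\le N$, trial $j$ *succeeds* if $E(z_j,s_j)$ occurs. In that case select a path $\gamma_j$ that realizes it, using only the arrows in its window, and put
$$z_{j+1}=z_j+(\alpha w-w/2,\,10mw),\qquad s_{j+1}=(\text{end time of }\gamma_j)+u.$$
If trial $j$ fails, put
$$z_{j+1}=z_j+(\alpha w,\,10mw),\qquad s_{j+1}=s_j+u.$$

Trial $j$ uses only arrows with heads in the slab $\{|L_2-10m(j-1)w|\le3mw\}$. These slabs are deterministic and disjoint, and $(z_j,s_j)$ is determined by the earlier ones. The successes are therefore independent, each with probability $P(E)\ge\beta'$.

Let $n=\lceil2u/\epsilon\rceil$ and $n'=\lceil2N\epsilon^{-1000}\rceil$. With probability tending to 1 as $\epsilon\to0$:

- the number $K$ of successes is at least $3\beta'N/4$;
- the indices of consecutive successes differ by at most $1/\epsilon$;
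- $G_n$ and $G_{n'}$ hold.

All points involved lie within $\epsilon^{-7000}$ of the origin, so both $G_n$ and $G_{n'}$ cover them. We show that these three statements are incompatible.

**Gluing.** Since $\epsilon^{-2}\le w^{1/5}$, we have $n^a\le Cw^{24/25}$. Hence $2n^a\le w/4$ for small $\epsilon$. By (4), each $\gamma_j$ has duration at least $\sqrt n$.

Let $j$ and $j+k$ be consecutive successes. From the end of $\gamma_j$ to the start of $\gamma_{j+k}$, the elapsed time is $U=ku\le n/2$. Let $y$ be the displacement between these points, and $\lambda=\Phi(Uv-y)$ the change in lag. By construction,
$$k\alpha w+w/4\le\lambda_1\le k\alpha w+3mw,\qquad6mkw\le\lambda_2\le14mkw.$$
Put $U'=U-w/4$ and $\lambda'=\Phi(U'v-y)$. Since $|\Phi v|_\infty\le1$,
$$k\alpha w\le\lambda_1'\le5mkw\le\lambda_2'\le15mkw.$$
Thus $\lambda'\in\mathcal C_\eta$ and $\lambda_1'+\lambda_2'\le20mkw\le\epsilon U'$. By (3), $y/U'\in B$, so $\|y\|\le U-2n^a$. Now (5) joins the start of $\gamma_j$ to the start of $\gamma_{j+k}$.

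**The contradiction.** Concatenating, we obtain an open path of duration at most $2N\epsilon^{-1000}$ along which $L_1$ changes by at most
$$N\alpha w-(K-1)w/2+6mw\le-\beta'Nw/8+7mw.$$
On the other hand, $(n')^a\le C\epsilon^{-4800}\le N$. So (4), applied with $n'$, shows that the change is at least $-3N$. This is impossible for small $\epsilon$, because $w\to\infty$ and $w=o(N)$.

For paths that end at time 0, run the trials backward in time. Now $\gamma_j$ ends at time $s_j$ with lag within $w/8$ of $z_j$. The increments of $z_j$ change sign, and $s_{j+1}$ is $u$ less than the start time of $\gamma_j$, or $u$ less than $s_j$ after a failure. The change in lag from the end of $\gamma_{j+k}$ to the start of $\gamma_j$ obeys the same bounds as $\lambda$, and the rest is unchanged. ∎

### 3.2. The lifetime of a window

Let
$$\pi(w,t)=\sup_zP\big(\text{some open path lies in }\mathcal W(z,w)\text{ throughout }[0,t]\big).$$
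Independence of disjoint time intervals gives $\pi(w,t+t')\le\pi(w,t)\pi(w,t')$. Let $T(w)$ be the least positive integer $t$ with $\pi(w,t)\le1/2$.

Put $J=48^{10}$, so that $48J=J^{1.1}$. Fix the $\eta$ given by Lemma 4 for $m=2J$ and $\beta=1/(40J)$.

**Lemma 5.** *At an $(\eta,\epsilon)$-corner with $\epsilon$ small enough:*

*(a) $T(w)\ge w^{1.2}$ for all $w\ge\epsilon^{-11}$.*

*(b) $T(\epsilon^{-11})\le\epsilon^{-50}$.*

*(c) If $\epsilon^{-11}\le w\le\epsilon^{-600}$ and $T(w)\le\epsilon^{-900}$, then $T(Jw)\le48J\,T(w)$.*

*Proof.* (a) Apply (G2) with $n=\lceil w^{1.2}\rceil$ at the point $(0,n)$. Since $n^a\le w$, the resulting path stays in a window of radius $w$. So $\pi(w,n)>1/2$.

(b) This is a change of measure in a thin tube, in the spirit of Wehr and Aizenman [19]. Let $w=\epsilon^{-11}$, $t=\lfloor\epsilon^{-50}\rfloor$ and $b=8w/t$. Suppose that with probability greater than $1/2$, some open path stays in $\mathcal W(z,w)$ throughout $[0,t]$.

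Divide all times by $1+b$. The arrows then have the law $P^b$ in which both rates are multiplied by $1+b$. The new lag of the path at time $s$ is its old lag at time $(1+b)s$ minus $bs\,\Phi v$. Here $bs\le8w$ throughout, and $bs\ge4w$ at the end. So the new path stays in $\mathcal W(z,9w)$, and its $L_1$ decreases by at least $4w\phi_1(v)-2w\ge w$.

Let $E'$ be the event that some open path in $\mathcal W(z,9w)$, starting at time 0 and of duration at most $t$, has $L_1$ decreasing by at least $w$. We have shown that $P^b(E')>1/2$. Lemma 4 gives $P(E')\le1/40$.

The arrows that determine $E'$ have total intensity $V\le Ct(w\epsilon^{-2})^2$. On these arrows the likelihood ratio $dP^b/dP$ has second moment $e^{b^2V}$, and $b^2V\le C\epsilon^2\le1$. By the Cauchy–Schwarz inequality, $P^b(E')^2\le e/40<1/4$, a contradiction.

(c) Let $t=6T(w)$ and $N=8J$, so that $\pi(w,t)\le2^{-6}$. Fix $z$. Apply Lemma 4 to $\mathcal W(z,Jw)$, with $w/2$ in place of $w$, at each of the times $0,t,\dots,Nt$. Its conclusion holds at all of them with probability at least $1-(N+1)\beta\ge3/4$.

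On that event, suppose an open path lies in $\mathcal W(z,Jw)$ throughout $[0,Nt]$. Its lag $Z(s)$ satisfies
$$Z_i(s')>Z_i(s)-w/2\quad\text{if }s\le s'\text{ and one of }s,s'\text{ is a multiple of }t.\tag{6}$$
Define
$$q_i(k)=\Big\lfloor\max_{l\le k}Z_i(lt)/w\Big\rfloor,\qquad0\le k\le N.$$
Each $q_i$ is nondecreasing and takes values in a fixed set of $2J+1$ consecutive integers. So there are at most $2^{2(10J+1)}$ possible sequences $q$. Each of them has at least $4J$ indices $k<N$ with $q(k+1)=q(k)$.

For such a $k$ and $s\in[kt,(k+1)t]$, (6) gives
$$wq_i(k)-w/2\le Z_i(s)\le w(q_i(k)+1)+w/2.$$
During this interval the path therefore stays in a window of radius $w$ determined by $q$. For a fixed $q$, the probability that all these windows are traversed is at most $2^{-6\cdot4J}$. Hence
$$\pi(Jw,Nt)\le\tfrac14+2^{20J+2-24J}\le\tfrac12.\qquad∎$$

*Proof of Lemma 3.* Let $w_j=J^j\epsilon^{-11}$. By Lemma 5(b), (c) and induction,
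$$T(w_j)\le\epsilon^{-50}w_j^{1.1}\le\epsilon^{-710}\quad\text{as long as }w_j\le\epsilon^{-600}.$$
Comparing with Lemma 5(a), each of these $w_j$ is at most $\epsilon^{-500}$. But the largest of them is at least $\epsilon^{-600}/J$. This is a contradiction for small $\epsilon$. ∎

## 4. Proof of Theorem 1

Fix $v\in\partial B$ and a Euclidean unit vector $e$ orthogonal to $v$. Let
$$f(y)=\|v+ye\|-1,\qquad\kappa(y)=\frac{f(y)+f(-y)}{y}\quad(y>0).$$
The function $f$ is convex and Lipschitz with $f(0)=0$. So $f(y)/y$ and $f(-y)/y$ are nondecreasing in $y>0$, and $0\le\kappa\le C$.

Take $\eta$ from Lemma 3 and put $\eta'=\eta/3$. We claim that for small $\epsilon$, uniformly in $v$,
$$\kappa(\epsilon^{3001})\le\max\{\epsilon,(1-\eta')\kappa(\epsilon)\}.\tag{7}$$

Suppose not, and write $\delta=\epsilon^{3001}$. Let $\phi_1$ and $\phi_2$ support $B$ at $v+\delta e$ and $v-\delta e$. Then $1-C\delta\le\phi_i(v)\le1$, and so $\phi_1(e)\ge f(\delta)/\delta$ and $-\phi_2(e)\ge f(-\delta)/\delta$. Therefore
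$$\sigma:=\phi_1(e)-\phi_2(e)\ge\kappa(\delta)>\epsilon.$$

Put $g=f(\epsilon)-\epsilon\phi_1(e)$. Admissibility gives $g\ge-C\delta$. Monotonicity of the difference quotients and the failure of (7) give
$$g\le\epsilon(\kappa(\epsilon)-\kappa(\delta))\le2\eta'\epsilon\sigma.$$
The point $x_1=(v+\epsilon e)/(1+f(\epsilon))$ lies in $B$, and
$$(1+f(\epsilon))\,\Phi(v-x_1)=(g,\ g+\epsilon\sigma)+O(\delta).$$
So $\Phi(v-B)$ contains a point $b_1(\alpha_1,1)$ with $|\alpha_1|\le\eta$ and $b_1\ge\epsilon^2/2$. In the same way it contains a point $b_2(1,\alpha_2)$ with $|\alpha_2|\le\eta$ and $b_2\ge\epsilon^2/2$.

The triangle spanned by these two points and 0 contains every $\lambda\in\mathcal C_\eta$ with $\lambda_1+\lambda_2\le\epsilon^3$. Also $C\delta\le\epsilon^{3000}$. We have found an $(\eta,\epsilon^3)$-corner, contrary to Lemma 3. This proves (7).

Iterating (7) from a fixed small $\epsilon$ gives $\kappa(\epsilon^{3001^k})\le C(1-\eta')^k$. Since $\kappa$ is monotone,
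$$\kappa(y)\le C(\log1/y)^{-c}\quad\text{for }0<y\le3/4.$$

Finally, let $\delta\le1/2$ be arbitrary, and let $\phi$ be admissible with $\phi(v)\ge1-\delta$. From $\phi(v\pm ye)\le1+f(\pm y)$ we get
$$-\frac{f(-y)+\delta}{y}\le\phi(e)\le\frac{f(y)+\delta}{y}.$$
With $y=\sqrt\delta$, this confines $\phi(e)$ to an interval of length $\kappa(\sqrt\delta)+2\sqrt\delta$ that does not depend on $\phi$. Since also $\phi(v)\in[1-\delta,1]$, the inequality in the theorem follows. It implies that the supporting functional at $v$ is unique and continuous in $v$. ∎

## 5. Proof of Lemma 1

Now $d\ge2$ is arbitrary. The outline follows the work of Kesten [13] and Alexander [1] on first-passage percolation.

Let $D(A,\ell)$ be the set of sites within sup-distance $\ell$ of $A$, and let $\xi^A_t$ be the process started from $A$. The dual process is
$$\zeta^{A,s}_t=\{y:(y,s-t)\to(x,s)\text{ for some }x\in A\}.$$
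It is Markov in $t$. It never becomes empty, since one can always go backward by following the voter arrows.

### 5.1. Linear growth

A *chain* is a sequence of arrows at increasing times, each starting at the site where the previous one ended.

**Lemma 6.** *(a) If $j\ge C_1t$, the probability that a chain of $j$ arrows in $[0,t]$ starts or ends at a given site is at most $2e^{-j}$.*

*(b) If $|y|_\infty\le\ell/2+ct$, then $P(y\notin\xi_t^{D(0,\ell)})\le Ce^{-c\ell}$.*

*(c) $P\big(\xi^x_\ell\ne\emptyset,\text{ and }D(x,ct)\not\subset\xi^x_t\text{ for some integer }t\ge\ell\big)\le Ce^{-c\ell}$.*

*Proof.* (a) The expected number of such chains starting at the site is $(2d(r+\theta)t)^j/j!$, and likewise for chains ending there.

(b) Go backward from $(y,t)$, following all voter arrows and those selective arrows that lead toward the origin. This traces an open path. Each coordinate $Z$ jumps toward 0 at rate $r+\theta$ and away from it at rate $r$. For small $\lambda>0$, the generator applied to $V=e^{\lambda|Z|}$ is at most $-c'V+C$. Hence
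$$P(|Z_t|>\ell)\le e^{-\lambda\ell}\big(e^{\lambda|Z_0|-c't}+C\big),$$
which proves (b).

(c) We use a restart argument. Let $\ell_k=2^k\ell_0$, $t_0=1$ and $t_{k+1}=t_k+K\ell_k$, where $K$ is an integer with $cK\ge2$ for the constant $c$ in (b). An *attempt* from $(x',s)$ has the following stages.

- Stage 0 is passed if the process started from $x'$ at time $s$ contains $D(x',\ell_0)$ at time $s+1$.
- Stage $k+1$ is passed if the process started from $D(x',\ell_k)$ at time $s+t_k$ contains $D(x',\ell_k/2)$ at every integer time up to $s+t_{k+1}$, and contains $D(x',\ell_{k+1})$ at that last time.

The stages are independent. Stage 0 is passed with positive probability, and by (b) stage $k+1$ fails with probability at most $C\ell_k^{d+1}e^{-c\ell_k}$. For large $\ell_0$, an attempt therefore passes all stages with positive probability. The duration of a failed attempt has an exponential tail.

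Begin with an attempt from $(x,0)$. After each failure, begin another from a site of $\xi^x$, unless $\xi^x$ is empty. The total time $\sigma$ spent on failures is a geometric sum of independent variables with exponential tails.

Fix a small $\delta>0$. Outside an event of probability $Ce^{-c\ell}$ we have $\sigma\le\delta\ell$, and by (a) all attempts start within $C\delta\ell$ of $x$. If also $\xi^x_\ell\ne\emptyset$, the last attempt passes all stages. Then for every integer $t\ge\ell$, $\xi_t^x$ contains a box of radius $c_1t$ centered within $C\delta\ell$ of $x$. Since $c_1$ does not depend on $\delta$, (c) follows. ∎

### 5.2. Concentration

Let $\zeta_n$ be the dual started from one site at the origin, and put
$$H_n(\rho)=\max_{y\in\zeta_n}\rho\cdot y.$$
Restarting from a maximizer shows that $EH_n(\rho)$ is superadditive. So
$$h(\rho):=\lim_n\frac{EH_n(\rho)}n=\sup_n\frac{EH_n(\rho)}n,\tag{8}$$
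and this is finite by Lemma 6(a).

The function $h$ is convex, positively homogeneous and invariant under the lattice symmetries. Following all voter arrows, together with the selective arrows that lead in one coordinate direction, shows that $h(\rho)\ge\theta|\rho|_\infty$. We let $B$ be the convex body with support function $h$.

**Lemma 7.** *For every $\delta>0$ and $k\ge2$ there is a $C$ such that for all $n\ge1$ and all unit vectors $\rho$,*
$$E|H_n(\rho)-nh(\rho)|^k\le Cn^{k(1/2+\delta)}.$$

*Proof.* We may assume that $\delta$ is small and $n$ is large. Let $\ell=\lceil n^\delta\rceil$ and
$$\psi_t(A)=E\max\{\rho\cdot y:y\in\zeta^{A,0}_t\}.$$
We claim that for nonempty $A,A'\subset D(0,n^2)$ and $t,m\le n$,
$$0\le\psi_{t+m}(A)-\psi_t(A)\le C(m+\ell),\tag{9}$$
$$\psi_t(A)\le\psi_t(A')+C\ell\quad\text{if }A\subset D(A',\ell).\tag{10}$$
By Lemma 6(a), the maxima involved have second moments bounded by a power of $n$. So events whose complements hold w.o.p. contribute $o(1)$ to these expectations.

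For the lower bound in (9), follow the voter arrows from a maximizer, which gives a walk of mean zero. The upper bound follows from Lemma 6(a) and a union bound.

For $t<\ell$, (10) follows from (9). For $t\ge\ell$, start the dual from $A$ at time 0 and the dual from $A'$ at time $K\ell$, where $K$ is a large integer. W.o.p., every $y\in\zeta^{A,0}_\ell$ is within $(C_1+2)\ell$ of $A'$. An open path of duration $\ell$ starts at each such $(y,-\ell)$. By Lemma 6(c), w.o.p. each such point is joined at time $K\ell$ to every site of $D(y,c(K+1)\ell)$, and this box meets $A'$.

Hence, w.o.p.,
$$\zeta^{A,0}_t\subset\zeta^{A',K\ell}_{t+K\ell}\quad\text{for all }t\ge\ell.$$
This gives $\psi_t(A)\le\psi_{t+K\ell}(A')+1$, and (9) yields (10).

Now consider the martingale $\psi_{n-j}(\zeta_j)$, $0\le j\le n$, which runs from $EH_n$ to $H_n$. W.o.p., $\zeta_j$ and $\zeta_{j+1}$ lie in $D(0,n^2)$, and each lies within distance $\ell$ of the other. By (9) and (10), the increment is then at most $C\ell$ in absolute value. The martingale also has all moments bounded by powers of $n$. So its increments have $L^k$ norm at most $C\ell$, and Burkholder's inequality gives
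$$E|H_n-EH_n|^k\le Cn^{k(1/2+\delta)}.\tag{11}$$

Next, $H_{2n}\le H_n+\max_{y\in\zeta_n}H_n^y$, where, given $\zeta_n$, each $H_n^y$ has the law of $H_n$. Since $E|\zeta_n|\le Cn^d$, (11) with $k\ge d/\delta$ gives
$$EH_{2n}\le2EH_n+Cn^{1/2+2\delta}.$$
Iterating this along $n,2n,4n,\dots$ and using (8), we get
$$0\le nh(\rho)-EH_n\le Cn^{1/2+2\delta}.$$
As $\delta$ is arbitrary, the lemma follows. ∎

### 5.3. The four estimates

We first work at integer times, in a region twice as large as the one in Lemma 1. Apply Lemma 7, Markov's inequality and a union bound, using a net of mesh $n^{-2}$ on the unit sphere. W.o.p., for all $(x,s)$ in the region, all integers $m\le n$ and all unit $\rho$,
$$\Big|\max_{y\in\zeta^{x,s}_m}\rho\cdot(y-x)-mh(\rho)\Big|\le(m\vee\sqrt n)^{0.52}.\tag{12}$$
Since $B=-B$, this gives (G1) with error $Cn^{0.52}$.

For (G2) we steer the dual as in Blackwell's approachability argument [3]. Let $k=\lceil\sqrt n\rceil$ and $y_0=x$. Given $y_j$, put $e_j=x-jkv-y_j$ and $\rho=e_j/|e_j|$, with $\rho$ arbitrary if $e_j=0$. Let $y_{j+1}$ maximize $\rho\cdot y$ over $\zeta_k^{y_j,s-jk}$.

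Because $-v\in B$, (12) gives $\rho\cdot(e_{j+1}-e_j)\le k^{0.52}$. By Lemma 6(a), w.o.p. all these steps stay within $Ck$ of their starting points. Hence
$$|e_{j+1}|^2\le(|e_j|+k^{0.52})^2+C_2^2k^2.$$
By induction, $|e_j|\le jk^{0.52}+C_2k\sqrt j$, which is at most $Cn^{0.76}$ for $j\le k$. This gives (G2) with error $Cn^{0.76}$, for all $v\in B$ at once.

For (G3), suppose an open path of duration $\sqrt n/2$ starts at $(x,s)$, and let $m=\lceil n^{0.77}\rceil$. By Lemma 6(c), w.o.p. every such point is joined to all of $D(x,cm)$ at time $s+m$.

Let $t>m$ and $\|y-x\|\le t-m$. Take the steered path that ends at $(y,s+t)$ and has velocity $(y-x)/(t-m)$. At time $s+m$ it is within $Cn^{0.76}\le cm$ of $x$. So $(x,s)\to(y,s+t)$.

The bound (G4), with $n^{0.6}$ in place of $n^a$, is the standard maximal estimate for simple random walk.

It remains to pass to real times. By Lemma 6(a), w.o.p. no chain in the region moves more than $n^{0.1}$ in one unit of time. Also, every point $(y,t)$ is the end of an open path starting at time $\lfloor t\rfloor$. Rounding times to integers therefore changes each estimate by $O(n^{0.1})$. All errors are $o(n^a)$, and Lemma 1 is proved. ∎

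## 6. Proof of Theorem 4

Write $h_M$ and $B_M$ to show the dependence on $M$. Consider the branching random walk on $\mathbb Z^d$ in which a particle jumps to each neighbor at rate $r$ and gives birth onto each neighbor at rate $\theta$. The dual is obtained from it by coalescing particles. For fixed $n$, the probability of a coalescence by time $n$ tends to 0 as $M\to\infty$.

Define $h_\infty$ by (8) for the branching random walk. Domination gives $h_M\le h_\infty$, and the supremum in (8) gives $\liminf_Mh_M\ge h_\infty$. So $B_M$ converges to the convex body $B_\infty$ with support function $h_\infty$.

By the shape theorem for branching random walk [2], $B_\infty=\{x:\Psi^*(x)\le0\}$, where $\Psi^*$ is the Legendre transform of
$$\Psi(\rho)=2(r+\theta)\sum_{i=1}^d\cosh\rho_i-2dr.$$
The function $\Psi^*$ is strictly convex, so $\partial B_\infty$ contains no segment. Consequently the length $\ell_M$ of the longest segment in $\partial B_M$ tends to 0. When $d=2$ this implies $p\to0$.

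Now fix $M$. In the setting of Lemma 2, the midpoint of $X_u/\|X_u\|$ and $X_s/\|X_s\|$ has norm at least $1-11u^{-1/10}$. By compactness, these two points are at distance at most $\ell_M+o(1)$ as $u\to\infty$.

Choose $k$ with $(9/10)^k\le\epsilon$. The iteration in the proof of Theorem 2 leads from time $t$ to time $t^\epsilon$ in at most $k$ steps. So the descendants at time $t$ of a cell alive at time $t^\epsilon$ lie in the union of $t^{9/10}B_M$ and a cone of aperture $Ck\ell_M+o(1)$. Here $C$ is uniform in large $M$. By (1), if $M$ is large enough, this set contains at most a fraction $\epsilon$ of $\xi_t$ for all large $t$. ∎
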